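\documentclass[letterpaper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title[Non-existence of Poincar\'e-Einstein fillings]{Loewner-Nirenberg barriers for Poincar\'e-Einstein manifolds and non-existence theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in every dimension $n+1\geq 4$, in particular in dimensions four and five, the Poincar\'e-Einstein filling problem can be unsolvable even when the topology of the filling is left free. The product of the round $\RP^2$ with a circle of radius $a$, which has a filling for $a\leq 1/\sqrt3$, has none for $a>2$. There are open sets of conformal classes of positive Yamabe type without any filling on $\CP^2\#\overline{\CP}{}^2$ and on $\CP^2\times S^{n-4}$. The obstruction is local on the boundary. It comes from a sharp inequality between distances in the filling and the Loewner-Nirenberg metrics of two disjoint boundary domains. We also prove that $S^{n-1}\times S^1$ has only its hyperbolic filling once the radius of the circle exceeds $2$.
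\end{abstract}

\maketitle

\section{Introduction}

Throughout, $n\geq3$ and $\overline X$ is a compact connected $(n+1)$-manifold with interior $X$ and boundary $M$. It need not be orientable. A complete metric $g_+$ on $X$ is \emph{Poincar\'e-Einstein} if
$$\Ric_{g_+}=-ng_+$$
and $\rho^2g_+$ extends to a $C^{3,\alpha}$ metric on $\overline X$ for a boundary defining function $\rho$. The class of $\hat g=\rho^2g_+|_{TM}$ is the conformal infinity, and we always assume that it contains a smooth metric. We then call $(X,g_+)$ a \emph{filling} of $(M,[\hat g])$. We write $\hat R$ for the scalar curvature of $\hat g$, and $R[h]$ for that of another metric $h$. A closed manifold is \emph{null-cobordant} if it bounds a compact manifold, orientable or not.

The basic question of the subject \cite{FG,Wi} is which conformal classes on a null-cobordant manifold have a filling; see also \cite[Problem 1.1]{CYZ}. Graham and Lee \cite{GL} filled the classes near the round sphere. For classes of positive Yamabe type on $S^3$, Anderson \cite{An2} introduced a degree theory. Building on the compactness theory of Chang and Ge \cite{ChG}, Loren \cite{Lo} and Mazurowski, Wang, Yao and Zhou \cite{MWYZ} have recently carried out the continuation argument for such classes, equivariantly.

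On the negative side, Gursky and Han \cite{GH} found conformal classes on $S^7$ with no filling on the ball $B^8$. They compared the Yamabe constant of the boundary with that of the compactification, and then used the Dirac operator. The comparison was developed further in \cite{CLW,WW}, and the obstruction in \cite{GHS}. This method needs a spin filling. In dimension four, Anderson \cite{An2} gave obstructions on some particular manifolds $X$ by extending boundary isometries to the interior; Delay \cite{De} has since shown, in higher dimension, that such extensions need not exist. These results leave open the possibility that a filling can always be found by changing the topology of $X$. Our main theorem shows that it cannot, already for $n=3$ and $n=4$.

\begin{theorem}\label{thm.main}
Let $M^n$ be a closed manifold satisfying one of the following:
\begin{itemize}
\item[(a)] $n=3$ and $M$ contains a two-sided embedded $\RP^2$;
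\item[(b)] $n\geq4$ and $M=M'\#P$, where $M'$ is arbitrary and $P$ has a metric of positive scalar curvature and is not null-cobordant, for instance $P=\CP^2$;
\item[(c)] $n\geq5$ and $M$ contains $\CP^2\times\R^{n-4}$ as an open subset.
\end{itemize}
Then $M$ carries a nonempty $C^2$-open set of smooth metrics whose conformal classes have no Poincar\'e-Einstein filling of any topology. On the null-cobordant manifolds
$$\RP^2\times S^1,\qquad \CP^2\#\overline{\CP}{}^2,\qquad \CP^2\times S^{n-4},$$
these metrics can be taken to have positive scalar curvature.
\end{theorem}

The proof also shows that adding further boundary components to the filling does not help.

Our tool is a comparison between boundary and interior of a different kind from those in \cite{GH,CLW}. It is pointwise, it is local on the boundary, and it needs no sign condition. For $x\in X$ and $p\in M$ put
\begin{equation}\label{def.phi}
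\phi_x(p)=\lim_{z\to p}\frac{2e^{-d(x,z)}}{\rho(z)},
\end{equation}
where $d$ is the distance of $g_+$. This function goes back to Dutta-Javaheri \cite{DJ} and Li-Qing-Shi \cite{LQS}. In hyperbolic space, $\phi_x^2\hat g$ is the round metric seen from $x$.

Call $(D,\lambda)$ a \emph{barrier} if $D\subset M$ is open, $\lambda$ is a smooth positive function on $D$ with compact sublevel sets, and $R[\lambda^2\hat g]\geq-n(n-1)$. For an open set $A\subset M$ and $p\in A$ define
$$\lambda_A(p)=\inf\{\lambda(p):\ (D,\lambda)\text{ is a barrier},\ p\in D,\ \overline D\subset A\}.$$
This is the Perron construction of the Loewner-Nirenberg metric $\lambda_A^2\hat g$ of $A$ \cite{LN,AM}. We shall use nothing about $\lambda_A$ beyond its definition.

\begin{theorem}\label{thm.ineq}
Let $(X,g_+)$ be a filling of $(M,[\hat g])$, and let $A,B\subset M$ be disjoint open sets. Then
\begin{equation}\label{ineq.main}
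\phi_x(p)\,\phi_x(q)\leq\lambda_A(p)\,\lambda_B(q)\qquad\text{for all }x\in X,\ p\in A,\ q\in B.
\end{equation}
If equality holds for one triple $(x,p,q)$, then $(X,g_+)$ is a warped product $(\R\times S,\ \ud r^2+\cosh^2r\,g_S)$.
\end{theorem}

Equality holds at the center of $\Hy^{n+1}$ when $A,B$ are opposite hemispheres with poles $p,q$. The inequality is an analogue of Lavrentiev's bound \cite{La} for the conformal radii of two disjoint plane domains. It also localizes the connectedness theorem of Witten-Yau \cite{WY} and Cai-Galloway \cite{CaG}: if $A$ is a component of $M$ with $\hat R\geq0$, then $\lambda_A=0$, so $B$ must be empty. The proof follows the Busemann function argument of \cite{CaG}, with barriers in place of boundary components.

On a large region of positive scalar curvature, Theorem \ref{thm.ineq} prevents any interior point from being close to two distant parts of the boundary. This gives a local obstruction. Let $B_L\subset\R^k$ be the open ball of radius $L$, and let $|\ud f|$ denote the Hilbert-Schmidt norm.

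\begin{theorem}\label{thm.local}
Suppose that $(M,[\hat g])$ has a filling. Let $U\subset M$ be open and $L\geq25$. Let $f:U\to B_L$ be a smooth proper map, and assume that on $U$
\begin{equation}\label{hyp.local}
\hat R\geq n(n-1),\qquad |\ud f|\leq1,\qquad |\Delta_{\hat g}f|\leq1.
\end{equation}
Then every regular fiber of $f$ is null-cobordant.
\end{theorem}

For products the constants are better. Let $S^1_a\subset\mathbb C$ be the circle of radius $a$, and set
$$a_n=2\sqrt{\frac{n}{3(n-2)}}\leq2.$$

\begin{theorem}\label{thm.circle}
Let $N^{n-1}$ be a closed manifold with scalar curvature at least $(n-1)(n-2)$, and let $a>a_n$. For every filling $X$ of $N\times S^1_a$, the projection onto $S^1_a$ extends continuously to $\overline X$. In particular, if a filling exists then $N$ is null-cobordant.
\end{theorem}

\begin{corollary}\label{cor}
Give $\RP^2$ and $S^{n-1}$ their metrics of curvature one.
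\begin{itemize}
\item[(1)] $\RP^2\times S^1_a$ has a filling if $a\leq1/\sqrt3$, and has no filling if $a>2$.
\item[(2)] If $a>a_n$, the only filling of $S^{n-1}\times S^1_a$ is the quotient of $\Hy^{n+1}$ by the dilation of ratio $e^{2\pi a}$.
\end{itemize}
\end{corollary}

Thus solvability can be lost along a path of homogeneous, locally conformally flat three-manifolds of positive scalar curvature. The fillings in (1) are the black holes of Hawking and Page \cite{HP}. Part (2) was proved by Chang, Yang and Zhang \cite{CYZ} for $a$ above a non-explicit constant depending on $n$.

Two questions are not settled here. Our three-dimensional examples are non-orientable, and we do not know an orientable one. Also, we do not claim that $a_n$ is optimal; the Hawking-Page metrics suggest the value $1/\sqrt{n(n-2)}$.

The plan is as follows. Section \ref{sec2} collects the properties of $\phi_x$. Section \ref{sec3} proves Theorem \ref{thm.ineq}, and Section \ref{sec4} deduces Theorems \ref{thm.local} and \ref{thm.circle}. Section \ref{sec5} describes a filling over a long round neck and proves Theorem \ref{thm.main}. Section \ref{sec6} proves Corollary \ref{cor}.

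\section{Distance Functions and Asymptotics}\label{sec2}

By the boundary regularity theorem of \cite{CDLS} and the expansion in \cite{FG}, each smooth representative $\hat g$ determines a collar $[0,\delta]\times M$ on which
\begin{equation}\label{eq.normal}
g_+=s^{-2}(\ud s^2+h_s),\qquad h_s=\hat g+O(s^2),\qquad \partial_sh_s=-2s\hat P+O(s^2).
\end{equation}
Here $\hat P$ is the Schouten tensor of $\hat g$, and $s/\rho\to1$ at $M$ when $\rho^2g_+|_{TM}=\hat g$. We give $\overline X$ the smooth structure of this collar. The outward mean curvature of $\{s=\eps\}$ is
\begin{equation}\label{eq.H}
H=n+\frac{\hat R}{2(n-1)}\,\eps^2+O(\eps^3).
\end{equation}
Take $\delta\leq1$ so small that $\frac14\hat g\leq h_s\leq4\hat g$ and $|\partial_sh_s|_{h_s}\leq1$. Then $b=-\log s$ satisfies
\begin{equation}\label{eq.convex}
\nabla^2b=s^{-2}\left(h_s-\tfrac s2\partial_sh_s\right)\geq\tfrac12(g_+-\ud b^2)
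\end{equation}
on the collar. Extend $s$ by the constant $\delta$, so that $\log s$ is $1$-Lipschitz on $X$.

Lemmas \ref{lem.phi}, \ref{lem.sub} and \ref{lem.vol} below are essentially contained in \cite{LQS,MWYZ}, and the estimate for geodesics in Lemma \ref{lem.loc} appears in \cite{MWYZ}. We include proofs of the forms that we need.

\begin{lemma}\label{lem.phi}
The limit \eqref{def.phi} exists uniformly in $p$, and $\phi_x$ is positive and Lipschitz. Replacing $\hat g$ by $\lambda^2\hat g$ replaces $\phi_x$ by $\phi_x/\lambda$. Moreover
\begin{equation}\label{eq.lip}
|\log\phi_x-\log\phi_y|\leq d(x,y),\qquad\text{and}\qquad \phi_{(s,p)}(p)=2/s.
\end{equation}
\end{lemma}

\begin{proof}
For $\eps<s(x)$ let $\beta_\eps(p)=d(x,(\eps,p))+\log\eps$. By the triangle inequality $\beta_\eps$ decreases as $\eps$ decreases, and $\beta_\eps\geq\log s(x)$.

Consider a unit speed minimizing geodesic $\gamma$ from $x$ to $(\eps,p)$. After the last time at which $s\geq s(x)$, the function $s$ is monotone along $\gamma$, by \eqref{eq.convex}. On this last arc let $\xi$ be the part of the covector $\dot\gamma^\flat$ tangent to $M$. Initially $|\xi|_{h_s}\leq1/s(x)$, and Hamilton's equations give
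$$\frac{\ud}{\ud t}|\xi|_{h_s}^2=\dot s\,(\partial_sh_s^{-1})(\xi,\xi).$$
Hence $|\xi|_{h_s}\leq2/s(x)$ at the endpoint. By the first variation formula, the $\beta_\eps$ are uniformly Lipschitz. So they converge uniformly to a Lipschitz function. The other assertions follow directly from the definition.
\end{proof}

\begin{lemma}\label{lem.loc}
Let $K,K'\subset M$ be disjoint compact sets. There is a compact set $C\subset X$ such that for all $x\in X$, $p\in K$ and $q\in K'$,
$$\phi_x(p)\phi_x(q)\leq\max_{y\in C}\phi_y(p)\phi_y(q).$$
As $x\to p_0\in M$, we have $\phi_x\to0$ uniformly on compact subsets of $M\setminus\{p_0\}$.
\end{lemma}

\begin{proof}
Let $\delta'\leq\delta$. Along a non-vertical unit speed geodesic in $\{s<\delta'\}$ we have $b''\geq\frac12(1-b'^2)$ and $|b'|<1$. Its projection to $M$ therefore has $\hat g$-length at most
$$2\delta'\int\sqrt{1-b'^2}\,\ud t\leq4\delta'\int\frac{b''\,\ud t}{\sqrt{1-b'^2}}\leq4\pi\delta'.$$
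Choose $4\pi\delta'<\operatorname{dist}(K,K')$ and put $C=\{s\geq\delta'\}$. A minimizing geodesic from $z=(\eps,p)$ to $z'=(\eps,q)$ then contains a point $y_\eps\in C$, and
$$d(x,z)+d(x,z')\geq d(y_\eps,z)+d(y_\eps,z').$$
Letting $\eps\to0$ along a sequence for which $y_\eps$ converges proves the first claim. In particular $\phi_x(p)\phi_x(q)$ is bounded on $X\times K\times K'$. Taking $x=(s,p)$ and using \eqref{eq.lip} proves the second claim.
\end{proof}

The next lemma contains the use of the Ricci curvature on which Theorems \ref{thm.ineq}--\ref{thm.circle} rest.

\begin{lemma}\label{lem.ric}
Let $K\subset M$ be compact and $\kappa\in\R$. Let $\lambda$ be smooth and positive near $K$, with $R[\lambda^2\hat g]\geq n(n-1)\kappa$ on $K$. Put
$$r(x)=\log\max_K(\phi_x/\lambda),$$
and let $O\subset X$ be the open set of $x$ for which all maximum points lie in the interior of $K$. Then $e^{2r}\geq\kappa$ on $O$. If $\kappa=-1$, then $\Delta_{g_+}r\geq n\tanh r$ on $O$ in the sense of distributions.
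\end{lemma}

\begin{proof}
Extend $\lambda$ from a neighborhood of $K$ to $M$ and use $\lambda^2\hat g$ as the representative. So we may assume $\lambda=1$. The functions
$$r_\eps(x)=\log(2/\eps)-d(x,\{\eps\}\times K)$$
converge locally uniformly to $r$. Let $x$ range over a compact subset of $O$ and let $\eps$ be small. Then the points of $\{\eps\}\times K$ nearest to $x$ lie over the interior of $K$. A minimizing geodesic from such a point to $x$ is normal to $\{s=\eps\}$, points inward, and has no focal point before $x$.

Parametrize this geodesic by $t=\log(2/\eps)-\text{arclength}$, so that $t$ decreases to $r_\eps(x)$. The mean curvature $H(t)$ of the parallel hypersurfaces, in the direction of increasing $t$, satisfies
$$H'\leq n-H^2/n.$$
For $\kappa'<\kappa$, the function
$$H_{\kappa'}(t)=n\,\frac{e^{2t}+\kappa'}{e^{2t}-\kappa'}$$
solves the corresponding equation. At $t=\log(2/\eps)$ it equals $n+\frac n2\kappa'\eps^2+O(\eps^4)$, which by \eqref{eq.H} is less than $H$ for small $\eps$. Therefore $H\geq H_{\kappa'}$ for all smaller $t$ at which both are defined.

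If $\kappa'>0$, then $H_{\kappa'}$ blows up at $e^{2t}=\kappa'$, so $e^{2r_\eps(x)}\geq\kappa'$. If $\kappa'<0$, then $H_{\kappa'}$ is smooth on $\R$. As in the usual Laplacian comparison theorem, we get $\Delta_{g_+}r_\eps\geq H_{\kappa'}(r_\eps)$ in the barrier sense, and hence in the sense of distributions. Now let $\eps\to0$ and $\kappa'\to\kappa$, and note that $H_{-1}=n\tanh$.
\end{proof}

\begin{lemma}\label{lem.sub}
At any local maximum $p$ of $\phi_x$,
\begin{equation}\label{eq.max}
n(n-1)\,\phi_x(p)^2\geq\hat R(p).
\end{equation}
The function $u_x=\phi_x^{(n-2)/2}$ satisfies, weakly on $M$,
\begin{equation}\label{eq.sub}
-\frac{4(n-1)}{n-2}\Delta_{\hat g}u_x+\hat Ru_x\leq n(n-1)\,u_x^{\frac{n+2}{n-2}}.
\end{equation}
\end{lemma}

\begin{proof}
Take coordinates $y$ centered at $p$. Apply Lemma \ref{lem.ric} with $\lambda=1+|y|^4$ and with $K$ a small closed ball, and shrink the ball to $p$. This gives \eqref{eq.max}. Since \eqref{eq.max} holds for every representative of $[\hat g]$, the inequality \eqref{eq.sub} holds in the viscosity sense. Its right side is a Lipschitz function, so it also holds weakly \cite{Is}.
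\end{proof}

Let $\omega_n$ be the volume of the unit $n$-sphere, and $V(\tau)$ the volume of a ball of radius $\tau$ in $\Hy^{n+1}$.

\begin{lemma}\label{lem.vol}
For every $x\in X$ and $\tau>0$,
\begin{equation}\label{eq.BG}
\frac1{\omega_n}\int_M\phi_x^n\,\ud V_{\hat g}\leq\frac{\Vol\,B(x,\tau)}{V(\tau)}\leq1.
\end{equation}
If $d(x,y)=t$ and $\sigma>0$, then the set $E=\{\phi_y<e^{t-\sigma}\phi_x\}$ satisfies
\begin{equation}\label{eq.dir}
\int_E\phi_x^n\,\ud V_{\hat g}\leq\big|\{v\in T_xX:\ |v|=1,\ d(y,\exp_xtv)\geq\sigma\}\big|.
\end{equation}
\end{lemma}

\begin{proof}
Fix a compact set $K\subset M$ and $\theta<1$. By Lemma \ref{lem.phi}, if $\delta'$ is small then $B(x,\tau)$ contains
$$G_\tau=\{(s,p):\ p\in K,\ 2e^{-\tau}/(\theta\phi_x(p))<s<\delta'\}.$$
By \eqref{eq.normal},
$$\lim_{\tau\to\infty}\frac{\Vol\,G_\tau}{V(\tau)}=\frac{\theta^n}{\omega_n}\int_K\phi_x^n\,\ud V_{\hat g}.$$
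Taking $K=M$ and using the Bishop-Gromov theorem gives \eqref{eq.BG}.

Now take $K\subset E$. If $\delta'$ is small, each $z\in G_\tau$ has $d(x,z)\geq t$ and $d(x,z)-d(y,z)<t-\sigma$. Let $v$ be the initial direction of a minimizing geodesic from $x$ to $z$. Then
$$d(y,z)\leq d(y,\exp_xtv)+d(x,z)-t,$$
so $d(y,\exp_xtv)>\sigma$. Bishop's bound for the Jacobian of $\exp_x$, integrated over these directions, gives \eqref{eq.dir}.
\end{proof}

\section{Proof of Theorem \ref{thm.ineq}}\label{sec3}

Let $(D,\lambda)$ and $(D',\lambda')$ be barriers with $\overline D\subset A$ and $\overline{D'}\subset B$. Define
$$r(x)=\log\max_D(\phi_x/\lambda),\qquad r'(x)=\log\max_{D'}(\phi_x/\lambda').$$
Both functions are $1$-Lipschitz. Since $\lambda$ is proper, for $x$ in a compact set the maximum points of $\phi_x/\lambda$ lie in a fixed set $\{\lambda<C\}$. Lemma \ref{lem.ric} with $K=\{\lambda\leq C\}$, and its analogue for $\lambda'$, give
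\begin{equation}\label{eq.rr}
\Delta_{g_+}r\geq n\tanh r,\qquad\Delta_{g_+}r'\geq n\tanh r'\qquad\text{on }X.
\end{equation}
By Lemma \ref{lem.loc} applied to $\overline D$ and $\overline{D'}$, the sum $r+r'$ attains its supremum over $X$. If this were positive, then $\tanh r+\tanh r'$ would be positive near a maximum point. So $r+r'$ would be strictly subharmonic there, which is impossible. Hence
\begin{equation}\label{eq.sum}
r+r'\leq0.
\end{equation}
This says that $\phi_x(p)\phi_x(q)\leq\lambda(p)\lambda'(q)$ for $p\in D$ and $q\in D'$. Taking the infimum over barriers proves \eqref{ineq.main}.

Now suppose that equality holds at $(x,p,q)$. Choose barriers with $\lambda_j(p)\to\lambda_A(p)$ and $\lambda_j'(q)\to\lambda_B(q)$. We have
$$r_j(x)\geq\log\frac{\phi_x(p)}{\lambda_j(p)},\qquad r_j'(x)\geq\log\frac{\phi_x(q)}{\lambda_j'(q)}.$$
Together with \eqref{eq.sum}, this shows that $r_j(x)$ and $r_j'(x)$ converge to opposite numbers. A subsequence of $(r_j,r_j')$ converges locally uniformly to a pair $(r,r')$. This pair satisfies \eqref{eq.rr} and \eqref{eq.sum}, with $r(x)+r'(x)=0$. Since $r\leq-r'$ and $\tanh$ is $1$-Lipschitz,
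$$\Delta_{g_+}(r+r')\geq n\big(\tanh r-\tanh(-r')\big)\geq n(r+r').$$
The strong maximum principle gives $r'=-r$. Thus $\Delta_{g_+}r=n\tanh r$, and $r$ is smooth.

Given $y\in X$, let $p_j$ maximize $\phi_y/\lambda_j$. Minimizing geodesics from $y$ to $(\eps,p_j)$ subconverge, as $\eps\to0$, to a ray along which $r_j$ increases at unit rate. Letting $j\to\infty$ gives such a ray for $r$. Hence $|\nabla r|\equiv1$. Bochner's formula now reads
$$|\nabla^2r|^2=n-n\cosh^{-2}r=(\Delta_{g_+}r)^2/n.$$
Since $\nabla^2r(\nabla r,\cdot)=0$, this forces $\nabla^2r=\tanh r\,(g_+-\ud r^2)$. The gradient flow of $r$ then identifies $X$ with the stated warped product over $S=\{r=0\}$. This proves Theorem \ref{thm.ineq}.

\section{Proof of Theorems \ref{thm.local} and \ref{thm.circle}}\label{sec4}

We shall produce barriers $\lambda=1/\varrho$ from the formula
\begin{equation}\label{eq.conf}
R[\varrho^{-2}\hat g]=\varrho^2\hat R+2(n-1)\varrho\,\Delta_{\hat g}\varrho-n(n-1)|\ud\varrho|^2.
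\end{equation}
The main step is to extend $f$ into the filling as a proper map.

\begin{proposition}\label{prop.ext}
Under the hypotheses of Theorem \ref{thm.local}, there are an open set $\mathcal O\subset\overline X$ and a smooth map $F:\mathcal O\to\R^k$ such that:
\begin{itemize}
\item[(i)] $\mathcal O\cap M=f^{-1}(B_{L-8})$, and $F=f$ on this set;
\item[(ii)] $F^{-1}(\overline B_{L-24})$ is compact;
\item[(iii)] for each $x\in\mathcal O\cap X$ there is $p\in U$ with $\phi_x(p)>\frac12$ and $|F(x)-f(p)|\leq15$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $U'=f^{-1}(B_{L-8})$, and let $K$ be its closure, which is a compact subset of $U$. We proceed through four claims.

\smallskip
(a) \emph{If $p,q\in K$ and $\phi_x(p),\phi_x(q)>\frac12$, then $|f(p)-f(q)|\leq14$.}

On $D=\{|f-f(p)|<7\}$ put $\varrho=(49-|f-f(p)|^2)/21$. By \eqref{hyp.local}, $|\ud\varrho|\leq\frac23$ and $\Delta_{\hat g}\varrho\geq-\frac{16}{21}$. So \eqref{eq.conf} gives
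$$R[\varrho^{-2}\hat g]\geq(n-1)\left(n\varrho^2-\tfrac{32}{21}\varrho-\tfrac49n\right)\geq-(n-1)\left(\tfrac1n+\tfrac49n\right)\geq-n(n-1).$$
As $f$ is proper, $(D,1/\varrho)$ is a barrier, and its value at $p$ is $3/7$. The same construction applies at $q$. If $|f(p)-f(q)|>14$, the two domains have disjoint closures. Theorem \ref{thm.ineq} then gives $\phi_x(p)\phi_x(q)\leq9/49<1/4$, a contradiction.

\smallskip
Let $E_x=\{p\in U':\phi_x(p)>\frac12\}$ and $\Omega=\{x\in X:E_x\neq\emptyset\}$. The set $\Omega$ is open, and on it we define the continuous map
$$F_0(x)=\frac{\int_{U'}f\,(\phi_x-\frac12)_+\,\ud V_{\hat g}}{\int_{U'}(\phi_x-\frac12)_+\,\ud V_{\hat g}}.$$
By (a),
\begin{equation}\label{eq.near}
|F_0(x)-f(p)|\leq14\qquad\text{whenever }p\in K\text{ and }\phi_x(p)>\tfrac12.
\end{equation}

\smallskip
(b) \emph{If $x_j\in\Omega$ converges to $p_0\in M$, then $p_0\in K$ and $F_0(x_j)\to f(p_0)$.}

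Indeed, by Lemma \ref{lem.loc} the nonempty sets $E_{x_j}$ shrink to $p_0$.

By \eqref{eq.lip}, every point of $X$ close enough to a point of $U'$ lies in $\Omega$. So $\mathcal O=\Omega\cup U'$ is open in $\overline X$, and setting $F_0=f$ on $U'$ extends $F_0$ continuously to $\mathcal O$.

\smallskip
(c) \emph{If $x\in\Omega$ and $|F_0(x)|\leq L-23$, then $\max_K\phi_x\geq1$.}

Let $p$ maximize $\phi_x$ on $K$. By \eqref{eq.near}, $|f(p)|\leq L-9$, so $p\in U'$. Thus $p$ is a local maximum of $\phi_x$ on $M$, and \eqref{eq.max} gives $\phi_x(p)\geq1$.

\smallskip
(d) \emph{The set $F_0^{-1}(\overline B_{L-23})$ is compact.}

Its intersection with $M$ is compact because $f$ is proper. Let $x_j\in\Omega$ lie in the set and converge to $x\in\overline X$. If $x\in X$, then $\max_K\phi_x\geq1$ by (c), so $x\in\Omega$. If $x\in M$, then $x\in K$ and $|f(x)|\leq L-23$ by (b), so $x\in U'$. In both cases $x$ belongs to the set, by continuity.

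\smallskip
Finally, choose a smooth map $F$ on $\mathcal O$ with $F=f$ on $U'$ and $|F-F_0|<1$. Then (i) holds, (ii) follows from (d), and (iii) follows from \eqref{eq.near}.
\end{proof}

To prove Theorem \ref{thm.local}, take a common regular value $y\in B_1$ of $F$ and $f$. Then $F^{-1}(y)$ is a compact manifold with boundary $f^{-1}(y)$. Any two regular fibers of the proper map $f:U\to B_L$ are cobordant, so they are all null-cobordant. This proves Theorem \ref{thm.local}.

\medskip
We turn to Theorem \ref{thm.circle}. Let $f:N\times S^1_a\to S^1_a\subset\mathbb C$ be the projection. On an arc with arclength coordinate $t\in(0,\pi a')$, where $a'<a$, take $\varrho=a'\sin(t/a')$. Since $\hat R\geq0$, formula \eqref{eq.conf} gives
$$R[\varrho^{-2}\hat g]\geq-2(n-1)\sin^2(t/a')-n(n-1)\cos^2(t/a')\geq-n(n-1).$$
Let $a'\to a$. If $A$ is the product of $N$ with an open half circle, we obtain
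$$\lambda_A\leq\frac1{a\sin(t/a)}.$$
Given $p,q$ with $f(p)\neq f(q)$, cut the circle into two halves at the midpoint of a shortest arc from $f(p)$ to $f(q)$. At both points $a\sin(t/a)=|f(p)-f(q)|/2$. So Theorem \ref{thm.ineq} gives
\begin{equation}\label{eq.chord}
\phi_x(p)\phi_x(q)\leq\frac4{|f(p)-f(q)|^2}.
\end{equation}

Since $a>a_n$, we can choose $c$ with
$$\frac2{\sqrt3\,a}<c<\sqrt{\frac{n-2}n}.$$
By \eqref{eq.max}, the set $E_x=\{\phi_x>c\}$ is nonempty for every $x\in X$. By \eqref{eq.chord}, any two points of $f(E_x)$ are at chordal distance less than $\sqrt3\,a$, that is, at an angle less than $2\pi/3$. Such a set lies in an arc of angle at most $2\pi/3$. Hence
$$G(x)=\int_Mf\,(\phi_x-c)_+\,\ud V_{\hat g}\in\mathbb C$$
never vanishes. The map $aG/|G|:X\to S^1_a$ is continuous. It extends continuously by $f$, because $E_x$ shrinks to $p_0$ as $x\to p_0\in M$. After smoothing this extension relative to $M$, a regular fiber is a compact manifold with boundary $N$. This proves Theorem \ref{thm.circle}.

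\section{Proof of Theorem \ref{thm.main}}\label{sec5}

\subsection*{Cases (a) and (c)}
Here $M$ contains $N\times\R^k$, where $N=\RP^2$ or $\CP^2$. In both cases $\chi(N)$ is odd, so $N$ is not null-cobordant. Give $N$ a metric of scalar curvature greater than $n(n-1)$. Choose a metric on $M$ which is the product metric on $N\times B_{60\sqrt k}$. Define $f(p,y)=y/(2\sqrt k)$ on $U=N\times B_{50\sqrt k}$.

This is a proper map onto $B_{25}$, and \eqref{hyp.local} holds strictly on $\overline U$. So \eqref{hyp.local} also holds for all $C^2$-nearby metrics. By Theorem \ref{thm.local}, none of them has a filling. The product of $N$ with a sufficiently large round $S^k$ satisfies the same strict inequalities in normal coordinates, and it has positive scalar curvature.

\subsection*{Round necks}
In case (b) the fibers will be spheres, so Theorem \ref{thm.local} gives no contradiction by itself. We need to know the cobordism class of the hypersurface that bounds such a sphere in the filling.

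Let $g_0$ be the product metric on $\mathcal C=S^{n-1}\times\R$, with unit sphere factor and axial coordinate $t$. A \emph{$(T,\eps)$-neck} in $(M,\hat g)$ is an embedded $S^{n-1}\times[-T,T]$ on which $\hat g$ is $\eps$-close to $g_0$ in $C^2$.

We identify $\mathcal C$ conformally with $\partial\Hy^{n+1}$ minus two points. For $z\in\Hy^{n+1}$, let $\psi_z^2g_0$ be the round metric seen from $z$. Put $m=2n/(n-2)$ and
$$\mathcal E(w)=\int_{\mathcal C}\left(\tfrac{4(n-1)}{n-2}|\ud w|^2+(n-1)(n-2)w^2\right)\ud V_{g_0}.$$
The sharp Sobolev inequality states that
\begin{equation}\label{eq.sob}
\mathcal E(w)\geq n(n-1)\,\omega_n^{2/n}\|w\|_m^2.
\end{equation}
By Lions' theorem \cite{Li}, if $w_j\geq0$, $\|w_j\|_m^m\to\omega_n$ and $\mathcal E(w_j)\to n(n-1)\omega_n$, then $\inf_z\|w_j-\psi_z^{(n-2)/2}\|_m\to0$.

Consider Poincar\'e-Einstein manifolds $X_j$ whose boundaries $(M_j,\hat g_j)$ contain $(T_j,\eps_j)$-necks, with $T_j\to\infty$ and $\eps_j\to0$. Call a sequence $x_j\in X_j$ \emph{central} if there are points $p_j$ in the necks with $t(p_j)$ bounded and $\liminf\phi_{x_j}(p_j)>0$. By \eqref{eq.lip}, any sequence at bounded distance from a central sequence is central.

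Fix cutoffs $0\leq\eta_j(t)\leq1$, equal to $1$ for $|t|\leq T_j/2$ and to $0$ for $|t|\geq T_j$, with $|\eta_j'|\leq4/T_j$. For $x\in X_j$, regard $w_x=\eta_ju_x$ as a function on $\mathcal C$.

\begin{lemma}\label{lem.neck}
Let $x_j$ be central. Then $(X_j,x_j)$ converges smoothly to $\Hy^{n+1}$ in the pointed sense, and $\inf_z\|w_{x_j}-\psi_z^{(n-2)/2}\|_m\to0$.
\end{lemma}

\begin{proof}
Write $u=u_{x_j}$, and let $\eta$ be either $\eta_j(t)$ or $\eta_j(2t)$. By \eqref{eq.BG}, $\int_{M_j}u^m\leq\omega_n$. H\"older's inequality then gives
$$\int u^2|\ud\eta|^2\leq C\Big(\int|\ud\eta|^n\Big)^{2/n}\to0.$$
Test \eqref{eq.sub} with $\eta^2u$, and use H\"older's inequality again. Since $\eps_j\to0$, this yields
\begin{equation}\label{eq.test}
(1-o(1))\,\mathcal E(\eta u)\leq n(n-1)\,\|\eta u\|_m^2\Big(\int_{\operatorname{supp}\eta}u^m\Big)^{2/n}+o(1).
\end{equation}

On the neck, $-\Delta u\leq Cu^{m-1}$. The standard $\eps$-regularity estimate for this inequality gives $u(p_j)\leq C\|u\|_{L^m(B(p_j,1))}$ whenever the norm on the right is small. Since $x_j$ is central, it follows that $\liminf\|\eta u\|_m>0$.

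Comparing \eqref{eq.sob} and \eqref{eq.test} for $\eta=\eta_j(2t)$, we find
$$\int_{|t|\leq T_j/2}u^m\to\omega_n.$$
Hence $\|w_{x_j}\|_m^m\to\omega_n$. By \eqref{eq.sob} and \eqref{eq.test} for $\eta=\eta_j$, also $\mathcal E(w_{x_j})\to n(n-1)\omega_n$. Lions' theorem gives the second assertion.

By \eqref{eq.BG}, we also have $\Vol\,B(x_j,\tau)/V(\tau)\to1$ for every $\tau$. The same holds for any sequence at bounded distance from $x_j$. Anderson's estimate for Einstein metrics with almost Euclidean volume ratios \cite{An1} bounds the harmonic radius from below on each ball $B(x_j,\tau)$. So every subsequence has a smooth complete pointed limit. This limit attains equality in the Bishop-Gromov theorem, and hence is $\Hy^{n+1}$.
\end{proof}

\begin{proposition}\label{prop.neck}
Given $n$ and $c,\ell>0$, there are $T,\eps>0$ with the following property. If $(M,\hat g)$ contains a $(T,\eps)$-neck, then for every filling $X$ the open set
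$$\Omega=\{x\in X:\ \phi_x(p)>c\text{ for some $p$ in the neck with }|t(p)|\leq\ell\}$$
has stably trivial tangent bundle.
\end{proposition}

\begin{proof}
It suffices to consider a sequence $X_j$ as above and to prove the conclusion for the sets $\Omega_j$ when $j$ is large. Every sequence $x_j\in\Omega_j$ is central.

The map $x\mapsto w_x$ is continuous into $L^m$. So there is a Borel map $\iota_j:X_j\to\Hy^{n+1}$, taking finitely many values on each compact set, such that
$$\|w_x-\psi_{\iota_j(x)}^{(n-2)/2}\|_m\leq\inf_z\|w_x-\psi_z^{(n-2)/2}\|_m+1/j.$$

\emph{Claim.} If $x_j,y_j$ are central and $d(x_j,y_j)\to\tau<\infty$, then $d(\iota_jx_j,\iota_jy_j)\to\tau$.

Use an isometry taking $\iota_jx_j$ to the center $o$ of the ball model, and let $z_j$ be the image of $\iota_jy_j$. Transplant all functions conformally to the unit sphere; this preserves $L^m$ norms. Now $\psi_z$ denotes the conformal factor relative to the unit sphere, so that $\max\psi_z=e^{d(o,z)}$. By Lemma \ref{lem.neck},
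$$w_{x_j}\to1,\qquad w_{y_j}-\psi_{z_j}^{(n-2)/2}\to0\qquad\text{in }L^m(S^n).$$
By \eqref{eq.lip}, $w_{y_j}$ is bounded below by a fixed positive multiple of $w_{x_j}$. Since $\psi_z\to0$ in measure as $z$ tends to infinity, the points $z_j$ stay bounded. Pass to a subsequence with $z_j\to z$. Then $\phi_{y_j}/\phi_{x_j}\to\psi_z$ in measure, and \eqref{eq.lip} gives $d(o,z)\leq\tau$.

Suppose that $d(o,z)<\tau-\sigma$ for some $\sigma>0$. Then the sets
$$E_j=\{\phi_{y_j}<e^{d(x_j,y_j)-\sigma}\phi_{x_j}\}$$
have asymptotically full measure in $S^n$, so $\int_{E_j}\phi_{x_j}^n\,\ud V_{\hat g_j}\to\omega_n$. But $(X_j,x_j)\to\Hy^{n+1}$ smoothly. So the set of directions on the right of \eqref{eq.dir} omits a cap of fixed radius. This contradiction proves the claim.

\smallskip
We now smooth $\iota_j$. View $\Hy^{n+1}$ as the hyperboloid in $\R^{n+1,1}$. Let $\zeta\geq0$ be a smooth function on $[0,\infty)$ that equals $1$ near $0$ and is supported in $[0,1)$. Define
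$$\Phi_j(x)=\int_{X_j}\zeta(d(x,y))\,\iota_j(y)\,\ud V(y)\in\R^{n+1,1},\qquad x\in\Omega_j.$$
By Lemma \ref{lem.neck}, for large $j$ the injectivity radius exceeds $1$ on $\Omega_j$. Hence $\Phi_j$ is smooth. Consider the bundle map
\begin{equation}\label{eq.frame}
\R\oplus T_xX_j\to\R^{n+1,1},\qquad(\mu,v)\mapsto\mu\,\Phi_j(x)+\ud\Phi_j(v).
\end{equation}
We assert that for large $j$ it is an isomorphism at every $x\in\Omega_j$. This will finish the proof.

Take any $x_j\in\Omega_j$. Composing with a Lorentz transformation, assume that $\iota_j(x_j)=o$. By Lemma \ref{lem.neck} and the claim, a subsequence of the maps $\iota_j|_{B(x_j,1)}$ converges uniformly to a distance preserving map $B(o,1)\to\Hy^{n+1}$. This is the restriction of an isometry, which we may take to be the identity. By symmetry, in $\Hy^{n+1}$ we have
$$\int\zeta(d(x,y))\,y\,\ud V(y)=Cx$$
for a constant $C>0$. Differentiating under the integral, we see that \eqref{eq.frame} at $x_j$ converges to $(\mu,v)\mapsto C(\mu o+v)$. This limit is an isomorphism, which proves the assertion.
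\end{proof}

\subsection*{Case (b)}
Let $P_0$ be the complement of a ball in $P$. By Gromov and Lawson \cite{GrL}, $P_0$ has a metric of positive scalar curvature which equals $g_0$ near its boundary. Give the complement of a ball in $M'$ any metric of the same form near its boundary. It can be chosen with positive scalar curvature if $M'$ admits such a metric. Join the two pieces by the cylinder $S^{n-1}\times[0,\Lambda]$, with $P_0$ at $t=0$, and call the resulting metric $\hat g_\Lambda$.

Fix $\kappa\in(0,1)$, independent of $\Lambda$, such that the scalar curvature exceeds $n(n-1)\kappa^2$ on $P_0$ and on the cylinder. Fix a smooth function $\nu\geq0$ on $[0,\infty)$ that vanishes near $0$ and satisfies
$$0\leq\nu'\leq\kappa/2,\qquad|\nu''|\leq\kappa^2/2,\qquad\nu'=\kappa/2\text{ for large }t.$$
Put $U=P_0\cup\{0\leq t<\Lambda\}$ and $L=\nu(\Lambda)$. Define $f=0$ on $P_0$ and $f=\nu(t)$ on the cylinder. Then $f:U\to(-L,L)$ is proper.

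Let $T,\eps$ be given by Proposition \ref{prop.neck} for $c=\kappa/2$ and $\ell=32/\kappa$. Take $\Lambda$ large, and let $\hat g$ be any metric sufficiently $C^2$-close to $\hat g_\Lambda$. Then $\kappa^2\hat g$ satisfies \eqref{hyp.local}, and $\hat g$ has a $(T,\eps)$-neck centered at $t=\Lambda/2$.

Suppose that $[\hat g]$ has a filling. Apply Proposition \ref{prop.ext} with the representative $\kappa^2\hat g$, and choose a regular value $y$ of $F$ with $|y-\nu(\Lambda/2)|<1$. By (iii), $F\geq-15$. So by (ii) the set $\{F\leq y\}$ is a compact manifold with corners. Its boundary is the union of $\{f\leq y\}\cong P_0$ and $Z=F^{-1}(y)$, glued along $\partial Z=S^{n-1}$. Let $\widehat Z$ be the closed manifold obtained by capping $Z$ with a disk. We have shown that $P\#\widehat Z$ is null-cobordant.

If $x\in Z\cap X$, then (iii) provides a point $p$ with $|t(p)-\Lambda/2|\leq32/\kappa$ and with $\phi_x(p)>\kappa/2$, computed for the representative $\hat g$. So $Z\cap X$ lies in the set $\Omega$ of Proposition \ref{prop.neck}. Since $Z$ has trivial normal bundle, $TZ$ is stably trivial.

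The restriction $H^i(\widehat Z;\mathbb Z_2)\to H^i(Z;\mathbb Z_2)$ is injective for $i<n$. Therefore $w_i(\widehat Z)=0$ for $0<i<n$. The Wu classes of $\widehat Z$ then vanish in degrees $0<i\leq n/2$, so Wu's formula gives $w_n(\widehat Z)=0$ as well. By Thom's theorem \cite{MS}, $\widehat Z$ is null-cobordant. Hence so is $P$, a contradiction.

For $\CP^2\#\overline{\CP}{}^2$, the metric $\hat g_\Lambda$ can be chosen with positive scalar curvature. This completes the proof of Theorem \ref{thm.main}.

\section{Proof of Corollary \ref{cor}}\label{sec6}

For (1), note that $a_3=2$. So non-existence for $a>2$ follows from Theorem \ref{thm.circle}. For existence, let $r_0>0$ and take the metric of \cite{HP},
$$W\,\ud\tau^2+W^{-1}\ud r^2+r^2g_{\RP^2},\qquad W=1+r^2-\frac{r_0+r_0^3}r,\qquad r\geq r_0,$$
where $\tau$ has period $2\pi a$. It is a smooth Poincar\'e-Einstein metric on $\R^2\times\RP^2$ when $a=2r_0/(1+3r_0^2)$, and its conformal infinity is $\RP^2\times S^1_a$. This expression for $a$ takes every value in $(0,1/\sqrt3\,]$.

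For (2), let $X$ be a filling. Use the map $\overline X\to S^1_a$ of Theorem \ref{thm.circle} to pull back the $j$-fold cover of the circle. This gives a Riemannian cover $X_j$ of $X$ which fills $S^{n-1}\times S^1_{ja}$.

Fix $x\in X$ and lifts $x_j\in X_j$. By \eqref{eq.max}, $\max\phi_{x_j}\geq\sqrt{(n-2)/n}$. Center a $(ja,0)$-neck at a maximum point of $\phi_{x_j}$. Then $x_j$ is central, so $(X_j,x_j)\to\Hy^{n+1}$ smoothly by Lemma \ref{lem.neck}. The curvature of $X_j$ at $x_j$ is that of $X$ at $x$. Hence $g_+$ has constant curvature $-1$.

Thus $X=\Hy^{n+1}/\Gamma$ is convex cocompact, and the domain of discontinuity of $\Gamma$ covers $S^{n-1}\times S^1_a$ conformally. A component of this domain is therefore conformally covered by $\mathcal C$. By Liouville's theorem, that covering is the standard embedding of $\mathcal C$ in $S^n$, up to a M\"obius transformation. So the domain of discontinuity is $\mathcal C$, and $\Gamma$ is the deck group of $\mathcal C\to S^{n-1}\times S^1_a$. This group is generated by the dilation of ratio $e^{2\pi a}$, which proves Corollary \ref{cor}.

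\begin{thebibliography}{MWYZ}

\bibitem[An1]{An1} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990), 429--445.

\bibitem[An2]{An2} M. T. Anderson, \emph{Einstein metrics with prescribed conformal infinity on 4-manifolds}, Geom. Funct. Anal. 18 (2008), 305--366.

\bibitem[AM]{AM} P. Aviles and R. C. McOwen, \emph{Complete conformal metrics with negative scalar curvature in compact Riemannian manifolds}, Duke Math. J. 56 (1988), 395--398.

\bibitem[CaG]{CaG} M. Cai and G. J. Galloway, \emph{Boundaries of zero scalar curvature in the AdS/CFT correspondence}, Adv. Theor. Math. Phys. 3 (1999), 1769--1783.

\bibitem[ChG]{ChG} S.-Y. A. Chang and Y. Ge, \emph{On the problem of filling by a Poincar\'e-Einstein metric in dimension 4}, arXiv:2509.18430.

\bibitem[CYZ]{CYZ} S.-Y. A. Chang, P. Yang and R. Zhang, \emph{On the Poincar\'e-Einstein manifolds with cylindrical conformal infinity}, arXiv:2509.20325.

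\bibitem[CLW]{CLW} X. Chen, M. Lai and F. Wang, \emph{Escobar-Yamabe compactifications for Poincar\'e-Einstein manifolds and rigidity theorems}, Adv. Math. 343 (2019), 16--35.

\bibitem[CDLS]{CDLS} P. T. Chru\'sciel, E. Delay, J. M. Lee and D. N. Skinner, \emph{Boundary regularity of conformally compact Einstein metrics}, J. Differential Geom. 69 (2005), 111--136.

\bibitem[De]{De} E. Delay, \emph{Symmetry breaking Poincar\'e-Einstein metrics and non-extendable boundary Killing fields}, arXiv:2611.30754.

\bibitem[DJ]{DJ} S. Dutta and M. Javaheri, \emph{Rigidity of conformally compact manifolds with the round sphere as the conformal infinity}, Adv. Math. 224 (2010), 525--538.

\bibitem[FG]{FG} C. Fefferman and C. R. Graham, \emph{The ambient metric}, Ann. of Math. Stud. 178, Princeton Univ. Press, 2012.

\bibitem[GL]{GL} C. R. Graham and J. M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. 87 (1991), 186--225.

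\bibitem[GrL]{GrL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980), 423--434.

\bibitem[GH]{GH} M. J. Gursky and Q. Han, \emph{Non-existence of Poincar\'e-Einstein manifolds with prescribed conformal infinity}, Geom. Funct. Anal. 27 (2017), 863--879.

\bibitem[GHS]{GHS} M. J. Gursky, Q. Han and S. Stolz, \emph{An invariant related to the existence of conformally compact Einstein fillings}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem[HP]{HP} S. W. Hawking and D. N. Page, \emph{Thermodynamics of black holes in anti-de Sitter space}, Comm. Math. Phys. 87 (1983), 577--588.

\bibitem[Is]{Is} H. Ishii, \emph{On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions}, Funkcial. Ekvac. 38 (1995), 101--120.

\bibitem[La]{La} M. A. Lavrentiev, \emph{On the theory of conformal mappings}, Trudy Fiz.-Mat. Inst. Steklov. 5 (1934), 159--245.

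\bibitem[LQS]{LQS} G. Li, J. Qing and Y. Shi, \emph{Gap phenomena and curvature estimates for conformally compact Einstein manifolds}, Trans. Amer. Math. Soc. 369 (2017), 4385--4413.

\bibitem[Li]{Li} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case, Part 1}, Rev. Mat. Iberoamericana 1 (1985), 145--201.

\bibitem[LN]{LN} C. Loewner and L. Nirenberg, \emph{Partial differential equations invariant under conformal or projective transformations}, in Contributions to Analysis, Academic Press, 1974, 245--272.

\bibitem[Lo]{Lo} J. Loren, \emph{Sharp Yamabe bounds for spherical three-space forms via four-dimensional Poincar\'e-Einstein compactness}, arXiv:2610.18793.

\bibitem[MWYZ]{MWYZ} L. Mazurowski, T. Wang, X. Yao and X. Zhou, \emph{A Poincar\'e-Einstein Liouville theorem and the Yamabe invariant of lens spaces}, arXiv:2611.08957.

\bibitem[MS]{MS} J. Milnor and J. Stasheff, \emph{Characteristic classes}, Ann. of Math. Stud. 76, Princeton Univ. Press, 1974.

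\bibitem[WW]{WW} X. Wang and Z. Wang, \emph{On a sharp inequality relating Yamabe invariants on a Poincar\'e-Einstein manifold}, arXiv:2109.06020.

\bibitem[Wi]{Wi} E. Witten, \emph{Anti de Sitter space and holography}, Adv. Theor. Math. Phys. 2 (1998), 253--291.

\bibitem[WY]{WY} E. Witten and S.-T. Yau, \emph{Connectedness of the boundary in the AdS/CFT correspondence}, Adv. Theor. Math. Phys. 3 (1999), 1635--1655.

\end{thebibliography}

\end{document}
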